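\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cinf}{\mathcal{C}_\infty}
\newcommand{\K}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Flow}{Flow}

\title[Isoperimetry of percolation clusters]{Isoperimetry of percolation clusters on graphs of polynomial growth. The sharp constant.}
\author{Claude}
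\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the infinite cluster of supercritical bond percolation on a transitive graph of polynomial growth of degree $d\geqslant 2$. We prove that its anchored isoperimetric profile at volume $N$, multiplied by $N^{1/d}$, converges almost surely to a deterministic positive constant. The optimal sets, once recentered and rescaled, approach the isoperimetric sets of an anisotropic perimeter on the associated Carnot group. The anisotropy is a flow constant, given by a variational formula. We also prove a law of large numbers for the maximal flow from a large set to infinity. The results hold in the whole supercritical phase and for all bounded i.i.d.\ capacities.
\end{abstract}

\maketitle

\tableofcontents

The isoperimetry of percolation clusters on $\mathbb{Z}^d$ is by now well understood. Bounds of the correct order were obtained first, in view of their consequences for the random walk \cite{BM,MR,Pete}. Benjamini conjectured that the rescaled isoperimetric ratio has a limit. This was proved in the plane by Biskup, Louidor, Procaccia and Rosenthal \cite{BLPR}. In higher dimensions it was proved by Gold \cite{Gold} for a modified Cheeger constant and by Dembin \cite{Dem1} for the anchored profile. The limit is the surface energy of a Wulff crystal, and the surface tension is the flow constant of Kesten \cite{Kesten}.

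On general transitive graphs, what has been established is the order of magnitude. Contreras, Martineau and Tassion \cite{CMT} constructed a coarse graining for graphs of polynomial growth. Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven \cite{DLRSV} showed that the infinite cluster always inherits the anchored isoperimetry of the graph up to constants, and we refer to them for the earlier cases. Sharp isoperimetry without percolation, on Cayley graphs of polynomial growth, is the subject of a recent paper by Mukherjee \cite{Muk}.

Here we determine the sharp constant and the limit shapes for the infinite cluster, on every transitive graph of polynomial growth and for every $p>p_c$. As far as we know, the existence of the limit was open even on the discrete Heisenberg group.

The proofs on $\mathbb{Z}^d$ cut a surface into nearly flat pieces and compare each piece with a minimal cutset in a cylinder. This is hard to imitate. The limit space is a Carnot group, whose law in general differs from that of the nilpotent group acting on the graph. Moreover, the flatness of boundaries of finite perimeter, classical in step two \cite{FSS}, has been announced in higher step only very recently \cite{Rect}. We use neither cylinders nor flat pieces. We define the flow constant by a convex problem and take upper bounds from its near minimizers. Lower bounds come from the dual objects, stationary flows, which apply to cutsets of any shape.

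Several ingredients are borrowed. Cell problems and their duals are standard in homogenization \cite{JKO,ChT}, and the duality between streams and cutsets was exploited on $\mathbb{Z}^d$ in \cite{CT}. The replacement of a cutset by one with few edges is an idea of Zhang \cite{Zhang}. A bound on the size of the interface was combined with concentration of measure in \cite{Zhang,RT,Wouts}. The splitting of a set into distant droplets follows Lions \cite{Lions}.

Section \ref{sec-results} contains the definitions and the statements. Section \ref{sec-cont} is deterministic and relates the graph to the Carnot group. In Section \ref{sec-flow} we estimate the capacity of cutsets with few edges, and in Section \ref{sec-cg} we reduce the general case to that one. The theorems are proved in Section \ref{sec-proofs}.

\section{The model and the main results}\label{sec-results}

\subsection{Percolation with random capacities}

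Let $G$ be a connected, locally finite, vertex-transitive graph of polynomial growth, with vertex set $V$, degree $\Delta$ and origin $o$. We write $B(x,r)$ for the closed ball in the graph distance $\dist$. There is an integer $d$ such that
\begin{equation}\label{eq-growth}
cr^d\leqslant |B(x,r)|\leqslant Cr^d,\qquad r\geqslant 1,
\end{equation}
see \cite{Tro,Gui}. We assume $d\geqslant2$ and set $\alpha=(d-1)/d$. The constants $c,C\in(0,\infty)$ may change from line to line. For $A\subset V$, $\partial A$ is the set of edges with exactly one endpoint in $A$.

The edges carry i.i.d.\ capacities $t_e\in[0,1]$, and $t(\Pi)$ is the total capacity of a set of edges $\Pi$. An edge is \emph{open} when $t_e>0$. We assume throughout that
\[
p=\PP(t_e>0)>p_c(G).
\]
We call $\Cinf$ the infinite open cluster, which is almost surely unique, and let $\theta=\PP(o\in\Cinf)>0$. Bernoulli percolation is the case $t_e\in\{0,1\}$, in which $t(\partial A)$ counts the open edges leaving $A$.

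Let $k$ be a positive multiple of $10$. A vertex $x$ is \emph{$k$-good} if some open path joins $B(x,k/10)$ to a vertex at distance $k$ from $x$, and if at most one cluster of the configuration restricted to $B(x,k/2)$ meets both $B(x,k/5)$ and the boundary of $B(x,k/2)$. This event depends only on the edges inside $B(x,k)$. The assumption $p>p_c$ is used through the following result.

\begin{theorem}[{\cite[Proposition 1.3 and Theorem 1.1]{CMT}}]\label{thm-CMT}
For $k$ large enough, $\PP(o\text{ is $k$-good})\geqslant 1-e^{-\sqrt k}$. The probability that the cluster of $o$ is finite and reaches distance $k$ is at most $Ce^{-ck}$.
\end{theorem}

\subsection{The Carnot group}

By Trofimov's theorem \cite{Tro}, $V$ has an invariant partition into finite blocks on which $\mathrm{Aut}(G)$ induces a finitely generated, virtually nilpotent group with finite stabilizers. Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in that group, and let $\mathcal{A}$ be its preimage in $\mathrm{Aut}(G)$. The group $\Gamma$ acts freely on the blocks, with finitely many orbits. Grouping together one block from each orbit, we obtain a map
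\[
\pi:V\to\Gamma,\qquad \pi(o)=1,\qquad \pi(\sigma x)=\bar\sigma\,\pi(x)\quad(\sigma\in\mathcal A),
\]
where $\bar\sigma$ is the image of $\sigma$ in $\Gamma$. All the fibers of $\pi$ have the same finite cardinality $m$. By equivariance, $\pi$ is a quasi-isometry for the word metric.

The following facts are classical \cite{Gui,Pansu,Bre}. The group $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group. We identify this group with its Lie algebra $\g$, equipped with the Campbell--Hausdorff product. Write $\g=W_1\oplus\dots\oplus W_s$, where $W_i\oplus\dots\oplus W_s$ is the $i$-th term of the lower central series, and fix a scalar product on $\g$. Then $d=\sum_i i\dim W_i$. The dilation $\delta_r$ multiplies $W_i$ by $r^i$. With $|g|=\max_i\|g_i\|^{1/i}$, Guivarc'h's estimate reads
\begin{equation}\label{eq-Gui}
c\dist(x,y)-C\leqslant|\pi(x)^{-1}\pi(y)|\leqslant C\dist(x,y)+C.
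\end{equation}
The product
\[
g*_nh=\delta_{1/n}(\delta_ng\cdot\delta_nh)
\]
is a polynomial in $(g,h,1/n)$. Its value $g*h$ at $1/n=0$ is a group law for which the dilations are automorphisms, and $(\g,*)$ is the \emph{Carnot group} of $G$. For each of these laws, the identity is $0$, the inverse of $g$ is $-g$, Lebesgue measure is bi-invariant, and the projection $a:\g\to W_1$ is a homomorphism.

We normalize Lebesgue measure so that $\Gamma$ has covolume $m$, and write $|E|$ for the measure of $E$. For $x\in V$ we let $a(x)=a(\pi(x))$. The \emph{position} of $x$ at scale $n\in\mathbb N$, seen from the base point $v\in V$, is
\[
x^{n,v}=\delta_{1/n}\big(\pi(v)^{-1}\pi(x)\big),\qquad x^n=x^{n,o}.
\]

The horizontal gradient $\nabla u(g)\in W_1$ of a smooth function is defined by $\nabla u(g)\cdot\xi=\frac{d}{dr}u(g*r\xi)|_{r=0}$ for $\xi\in W_1$. The horizontal divergence of a field $\eta:\g\to W_1$ is $\dv\eta=\sum_i e_i\cdot\nabla(\eta\cdot e_i)$, where $(e_i)$ is an orthonormal basis of $W_1$. We have $\int u\dv\eta=-\int\eta\cdot\nabla u$ when $\eta$ has compact support.

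\subsection{The flow constant}

A family of random variables $f(x)=f(t,x)$, $x\in V$, is \emph{stationary} if $f(\sigma t,\sigma x)=f(t,x)$ almost surely for every $\sigma\in\mathcal A$ and $x\in V$. The same term applies to families indexed by pairs of vertices. The mean of $f$ is
\[
\langle f\rangle=\frac1m\sum_{x\in\pi^{-1}(1)}\EE f(x).
\]
We say that $f$ has \emph{range} $R$ if $f(x)$ depends only on the capacities inside $B(x,R)$. Let $\mathcal L$ be the vector space of bounded stationary families of finite range.

\begin{definition}
The \emph{flow constant} in the direction $\xi\in W_1$ is
\begin{equation}\label{eq-nu}
\nu(\xi)=\inf_{f\in\mathcal L}\Big\langle\frac12\sum_{y\sim x}t_{xy}\,\big|\xi\cdot(a(y)-a(x))+f(y)-f(x)\big|\Big\rangle .
\end{equation}
\end{definition}

Since $\mathcal L$ is a vector space, $\nu$ is a seminorm. It is therefore the support function of the compact, convex and symmetric set
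\[
\mathcal P=\{\eta\in W_1:\eta\cdot\xi\leqslant\nu(\xi)\text{ for all }\xi\in W_1\}.
\]
We define the \emph{surface energy} of a Borel set $E\subset\g$, and the corresponding isoperimetric constant, by
\[
\F(E)=\sup\Big\{\int_E\dv\eta:\eta\in C_c^\infty(\g;\mathcal P)\Big\},\qquad
\iota=\inf_{0<|E|<\infty}\frac{\F(E)}{|E|^\alpha}.
\]
The energy is invariant under left translations, and $\F(\delta_rE)=r^{d-1}\F(E)$. A set that achieves $\iota$ is called \emph{isoperimetric}.

\begin{proposition}\label{prop-pos}
The constant $\iota$ is positive and finite, and $\nu$ is a norm.
\end{proposition}

Thus $\F$ is a sub-Finsler perimeter. Isoperimetric sets for such perimeters are known to exist \cite{LR,Poz}, and our proof gives their existence again. When $\g$ is abelian they are the Wulff crystals of $\nu$.

\subsection{The isoperimetric profile}

A finite set $H\ni o$ is \emph{admissible} if each of its vertices is joined to $o$ by an open path inside $H$. The anchored isoperimetric profile is
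\[
\Phi(N)=\min\Big\{\frac{t(\partial H)}{|H|}:H\text{ admissible},\ |H|\leqslant N\Big\}.
\]
Our main result gives its exact asymptotics.

\begin{theorem}\label{thm-profile}
Almost surely on the event $\{o\in\Cinf\}$,
\[
\lim_{N\to\infty}N^{1/d}\,\Phi(N)=\iota\,\theta^{-(d-1)/d}.
\]
\end{theorem}

In particular, the right-hand side does not depend on the choice of $\pi$ or of the spaces $W_i$.

Next we describe the sets that achieve $\Phi(N)$. Let $\mathcal O_N$ be their collection and let $n=\lceil N^{1/d}\rceil$. For $H\in\mathcal O_N$ and $v\in V$, we call $\mu_H^v$ the law of $x^{n,v}$ when $x$ is uniform in $H$. Let $\mathcal W$ be the set of uniform probability measures on isoperimetric sets of volume $1/\theta$, and let $d_{\mathrm{LP}}$ be the L\'evy--Prokhorov distance.

\begin{theorem}\label{thm-shape}
Almost surely on the event $\{o\in\Cinf\}$,
\[
\lim_{N\to\infty}\min_{H\in\mathcal O_N}\frac{|H|}{N}=1
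\qquad\text{and}\qquad
\lim_{N\to\infty}\max_{H\in\mathcal O_N}\ \inf_{v\in V}d_{\mathrm{LP}}(\mu_H^v,\mathcal W)=0 .
\]
\end{theorem}

We make no claim about the uniqueness of isoperimetric sets up to translation.

\subsection{Maximal flows}

By the max-flow min-cut theorem, the maximal flow from a finite set $D$ to infinity is
\[
\Flow(D)=\inf\{t(\partial S):S\supset D,\ S\text{ finite}\}.
\]
For convex sets in $\mathbb Z^d$, the next theorem is due to Dembin \cite{Dem2}.

\begin{theorem}\label{thm-flow}
Let $U\subset\g$ be a bounded open set such that $0\in U$ and $\delta_r\overline U\subset U$ for all $r\in(0,1)$. Almost surely,
\[
\lim_{n\to\infty}\frac{\Flow(\{x:x^n\in U\})}{n^{d-1}}=\inf\{\F(E):E\supset U,\ |E|<\infty\}\in(0,\infty).
\]
\end{theorem}

\section{From the graph to the Carnot group}\label{sec-cont}

No probability is involved in this section, and $\nu$ is only known to be a seminorm. If $\sigma\in\mathcal A$ satisfies $\bar\sigma=\pi(v)$, then $(\sigma x)^{n,v}=x^n$, and $\dist(\sigma o,v)$ is bounded independently of $v$. Hence statements made for the base point $o$ carry over to all base points, uniformly.

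\subsection{Rescaled positions}

By \eqref{eq-Gui}, the positions of the vertices of $B(o,Rn)$ stay in a compact set. Conversely, the vertices whose position lies in a given compact set belong to $B(o,Rn)$ for some $R$.

\begin{lemma}\label{lem-pos}
\begin{enumerate}[i.]
\item For $\chi\in C_c(\g)$, $n^{-d}\sum_x\chi(x^n)\to\int\chi$.
\item Given a compact set $Q$ and $\eps>0$, there is $\eps'>0$ such that, for $n$ large and $x^n\in Q$,
\begin{align*}
\|x^n-y^n\|\leqslant\eps'&\ \Longrightarrow\ \dist(x,y)\leqslant\eps n,\\
\dist(x,y)\leqslant\eps'n&\ \Longrightarrow\ \|x^n-y^n\|\leqslant\eps .
\end{align*}
\item For $u\in C_c^\infty(\g)$, uniformly over $x\sim y$,
\[
u(y^n)-u(x^n)=n^{-1}\nabla u(x^n)\cdot(a(y)-a(x))+O(n^{-2}).
\]
\item Let $U$ be open and connected, and let $Q\subset U$ be compact. There is $c>0$ such that, for $n$ large, any two vertices with positions in $Q$ are joined by a path whose $cn$-neighborhood has all its positions in $U$.
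\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a bounded fundamental domain for $\Gamma$. The sets $\delta_{1/n}(\gamma F)=\delta_{1/n}\gamma*_n\delta_{1/n}F$ form a partition of $\g$ and have measure $mn^{-d}$. They shrink to the points $\delta_{1/n}\gamma$, locally uniformly. This proves (i).

Let $h=\delta_{1/n}(\pi(x)^{-1}\pi(y))$, so that $y^n=x^n*_nh$ and $h=(-x^n)*_ny^n$. Then (ii) follows from \eqref{eq-Gui} and from the equicontinuity of the laws $*_n$ on compact sets.

If $x\sim y$, then $\pi(x)^{-1}\pi(y)$ takes finitely many values, so $h=(a(y)-a(x))/n+O(n^{-2})$. The polynomial $g*_nh-g*h$ vanishes when $h=0$ and when $1/n=0$. It is thus $O(\|h\|/n)$ on compact sets, and (iii) follows from Taylor's formula.

For (iv), enlarge $Q$ so that it is connected. Two points of $Q$ are then joined by a chain in $Q$ with arbitrarily small steps. By (i), for $n$ large every point of $Q$ is close to the position of a vertex. Replace the points of the chain by such vertices, join consecutive ones by geodesics, and apply the two implications of (ii).
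\end{proof}

\subsection{Compactness}

For $r\geqslant2$, let $k_r(x,y)$ be the stochastic kernel proportional to $(1-\dist(x,y)/r)_+$. It is symmetric by transitivity, and \eqref{eq-growth} gives
\begin{equation}\label{eq-kernel}
k_r(x,y)\leqslant Cr^{-d},\qquad |k_r(x,y)-k_r(x',y)|\leqslant Cr^{-d-1}\dist(x,x').
\end{equation}
The following estimates go back to \cite{CS}.

\begin{lemma}
For every finite $A\subset V$ and $r\geqslant 2$,
\begin{align}
\sum_x|\one_A(x)-k_r\one_A(x)|&\leqslant Cr|\partial A|,\label{eq-smooth}\\
|A|^\alpha&\leqslant C|\partial A|.\label{eq-iso}
\end{align}
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, let $T(\gamma)$ be the sum of $|\one_A(x)-\one_A(y)|$ over the pairs with $\pi(y)=\pi(x)\gamma$. If $\gamma$ is a generator or the identity, such pairs are at bounded distance, so $T(\gamma)\leqslant C|\partial A|$. Averaging the triangle inequality over the intermediate fiber gives $T(\gamma\gamma')\leqslant T(\gamma)+T(\gamma')$. The pairs at distance at most $r$ involve at most $Cr^d$ elements $\gamma$, each of length at most $Cr$. This proves \eqref{eq-smooth}. When $r$ is a large multiple of $|A|^{1/d}$ we have $k_r\one_A\leqslant1/2$, and \eqref{eq-iso} follows.
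\end{proof}

For $A\subset V$, let $\lambda_n^v(A)$ be the measure on $\g$ that gives mass $n^{-d}$ to $x^{n,v}$ for each $x\in A$. We identify an absolutely continuous measure with its density. Sequences may be indexed by any infinite set of integers.

\begin{proposition}\label{prop-compact}
Let $A_n$ be finite sets with $|\partial A_n|\leqslant Mn^{d-1}$.
\begin{enumerate}[i.]
\item For any base points $v_n$, a subsequence of $\lambda_n^{v_n}(A_n)$ converges vaguely to $\one_E$, for some set $E$ of finite measure.
\item Along a subsequence, there is an at most countable family of sequences $v_n^j\in A_n$, each defined for $n$ large, such that
\begin{equation}\label{eq-drops}
\frac{\dist(v_n^i,v_n^j)}{n}\to\infty\quad(i\neq j),\qquad\lambda_n^{v_n^j}(A_n)\to\one_{E_j}\text{ vaguely}.
\end{equation}
Moreover, for every $\eps>0$ there are a finite set of indices $J$ and $R<\infty$ with
\begin{equation}\label{eq-tight}
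\limsup_n n^{-d}\Big|A_n\setminus\bigcup_{j\in J}B(v_n^j,Rn)\Big|\leqslant\eps .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may depend on $M$. By \eqref{eq-iso}, $|A_n|\leqslant Cn^d$. For $\eps\in(0,1)$ let $f_n=k_{\eps n}\one_{A_n}$. Then
\begin{equation}\label{eq-fn}
\sum_x|\one_{A_n}(x)-f_n(x)|\leqslant C\eps n^d,\qquad|f_n(x)-f_n(y)|\leqslant\frac{C\dist(x,y)}{\eps n}.
\end{equation}

(i) By Lemma \ref{lem-pos} (i), a subsequence converges vaguely to an integrable density $u$ with values in $[0,1]$. Fix a box $Q_0\subset\g$. By Lemma \ref{lem-pos} (ii), we can divide it into finitely many boxes $Q$ so small that, for $n$ large, $f_n$ varies by at most $\eps$ over the vertices with position in $Q$. If a fraction $b$ of these vertices belongs to $A_n$, the mean distance from $\one_{A_n}$ to any constant is at least $b(1-b)$. Letting $n\to\infty$ in \eqref{eq-fn}, we get
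\[
\sum_Q|Q|\,u_Q(1-u_Q)\leqslant(C+|Q_0|)\eps,
\]
where $u_Q$ is the mean of $u$ on $Q$. By concavity, the left-hand side is at least $\int_{Q_0}u(1-u)$. Since $\eps$ and $Q_0$ are arbitrary, $u$ is an indicator function.

(ii) All but $C\eps n^d$ vertices of $A_n$ satisfy $f_n(x)\geqslant1/2$, and hence $|A_n\cap B(x,\eps n)|\geqslant c(\eps n)^d$. Among these vertices choose a maximal set with mutual distances larger than $2n$. It has at most $C\eps^{-d}$ elements, and the balls of radius $2n$ around them cover all but $C\eps n^d$ vertices of $A_n$.

Doing this for $\eps=1/2,1/3,\dots$ produces countably many sequences of vertices. By a diagonal extraction we may assume that the number of chosen vertices is eventually constant for each $\eps$, that all mutual distances divided by $n$ converge in $[0,\infty]$, and that (i) holds for each sequence. Two sequences are equivalent when their limiting distance is finite. We keep one sequence from each class.
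\end{proof}

\subsection{Smooth profiles}

Let $u\in C_c^\infty(\g;[0,1])$, and let $Du$ be its Euclidean gradient. If $r\in(0,1)$ is a regular value of $u$ and $O$ is a union of components of $\{u>r\}$, the divergence theorem gives
\begin{equation}\label{eq-div}
\F(O)\leqslant\int_{\partial O}\frac{\nu(\nabla u)}{\|Du\|}.
\end{equation}
By Sard's theorem almost every value is regular, and by the coarea formula
\begin{equation}\label{eq-coarea}
\int_0^1dr\int_{\{u=r\}}\frac{\nu(\nabla u)}{\|Du\|}=\int\nu(\nabla u).
\end{equation}
In particular $\iota<\infty$, and
\begin{equation}\label{eq-sob}
\iota\,|\{u=1\}|^\alpha\leqslant\int\nu(\nabla u).
\end{equation}

\begin{lemma}\label{lem-approx}
Let $\eps\in(0,1)$.
\begin{enumerate}[i.]
\item Let $E$ have finite measure and contain a neighborhood of a compact set $Q$, possibly empty. There is $u\in C_c^\infty(\g;[0,1])$ with $u=1$ on $Q$, $\|u-\one_E\|_{L^1}\leqslant\eps$ and $\int\nu(\nabla u)\leqslant\F(E)+\eps$. If $E$ is bounded, we can also require $|\supp u|\leqslant|\overline E|+\eps$.
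\item There are $u\in C_c^\infty(\g;[0,1])$ and a connected open set $U\ni0$ such that $u=1$ on $U$ and
\[
1-\eps\leqslant\theta|U|\leqslant\theta|\supp u|<1,\qquad\int\nu(\nabla u)\leqslant\iota\theta^{-\alpha}+\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\rho$ be a smooth probability density supported near $0$, and set
\[
w(g)=\int\rho(h)\one_{h*E}(g)\,dh=\int_E\rho(g*(-h))\,dh .
\]
By left invariance, $\int w\dv\eta\leqslant\F(E)$ for every $\eta\in C_c^\infty(\g;\mathcal P)$. Integrating by parts and optimizing over $\eta$ gives $\int\nu(\nabla w)\leqslant\F(E)$. As the support of $\rho$ shrinks, $w\to\one_E$ in $L^1$ and eventually $w=1$ on $Q$. If $E$ is bounded we take $u=w$, whose support lies in $\supp\rho*\overline E$. Otherwise we multiply $w$ by $\chi\circ\delta_{1/R}$, where $\chi$ is a cutoff function equal to $1$ near $0$ and $R$ is large. This adds at most $C|E|/R$ to the energy.

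(ii) Apply (i) to a set $E$ that nearly achieves $\iota$, with a very small error. By \eqref{eq-coarea}, there is a regular value $r$ such that $\{u>r\}$ has nearly the volume of $E$, while the integral over $\{u=r\}$ exceeds $\F(E)$ by an arbitrarily small amount. Since $b\mapsto b^\alpha$ is subadditive, \eqref{eq-div} shows that some component $O$ of $\{u>r\}$ nearly achieves $\iota$. This set is bounded, open and connected, and $|\overline O|=|O|$. Choose a connected open set $U$ with $\overline U\subset O$ and $|U|$ close to $|O|$, and apply (i) to $O$ and $Q=\overline U$. A left translation and a dilation complete the proof.
\end{proof}

\section{The flow constant}\label{sec-flow}

We show here that $\F$ governs the capacity of cutsets with $O(n^{d-1})$ edges. We shall use the following law of large numbers. Let $f$ be stationary with $|f|\leqslant1$ and range $R\in[1,n]$, and let $\chi\in C_c(\g)$. Then
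\begin{equation}\label{eq-lln}
\PP\Big(\Big|n^{-d}\sum_x\chi(x^n)\big(f(x)-\langle f\rangle\big)\Big|\geqslant\eps\Big)\leqslant2\exp\big(-c_\chi\eps^2n^dR^{-2d}\big).
\end{equation}
Indeed, the sum is centered because $\chi(x^n)$ is constant on the fibers of $\pi$. It depends on $O(n^d)$ capacities, and each of them changes it by $O(R^d)$. So \eqref{eq-lln} is the bounded differences inequality.

\subsection{Upper bound}

\begin{proposition}\label{prop-upper}
Let $u\in C_c^\infty(\g;[0,1])$. Almost surely, there are sets $A_n$ with
\[
\{x:u(x^n)=1\}\subset A_n\subset\{x:u(x^n)>0\}
\quad\text{and}\quad
\limsup_n\frac{t(\partial A_n)}{n^{d-1}}\leqslant\int\nu(\nabla u).
\]
\end{proposition}

\begin{proof}
Let $A_n$ minimize $t(\partial A_n)$ under the two inclusions, and fix $\eps>0$. Choose finitely many vectors $\xi_i\in W_1$ and smooth functions $\chi_i\geqslant0$ with the following properties. Each $\chi_i$ has compact support in $\{\nabla u\neq0\}$, and $\|\nabla u-\xi_i\|\leqslant\eps$ on that support. The sum $\sum_i\chi_i$ is at most $1$, and it equals $1$ where $\|\nabla u\|\geqslant\eps$. Then
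\[
\Big\|\nabla u-\sum_i\chi_i\xi_i\Big\|\leqslant2\eps .
\]
Take $f_i\in\mathcal L$ such that
\[
F_i(x)=\frac12\sum_{y\sim x}t_{xy}\big|\xi_i\cdot(a(y)-a(x))+f_i(y)-f_i(x)\big|
\]
has mean at most $\nu(\xi_i)+\eps$, and define
\[
u_n(x)=u(x^n)+\frac1n\sum_i\chi_i(x^n)f_i(x).
\]
Lemma \ref{lem-pos} (iii), applied to $u$ and to the $\chi_i$, gives
\[
\frac1{n^{d-1}}\sum_{\{x,y\}:\,x\sim y}t_{xy}|u_n(y)-u_n(x)|\leqslant\sum_i\frac1{n^d}\sum_x\chi_i(x^n)F_i(x)+C_u\eps+o(1).
\]
By \eqref{eq-lln} and the Borel--Cantelli lemma, the upper limit of the right-hand side is almost surely at most $\int\nu(\nabla u)+C_u'\eps$.

The gradient of $u$ vanishes where $u\in\{0,1\}$, so $u_n(x)=u(x^n)$ at such positions. Hence each set $\{u_n>r\}$ with $r\in(0,1)$ satisfies the two inclusions, and
\[
t(\partial A_n)\leqslant\int_0^1t(\partial\{u_n>r\})\,dr\leqslant\sum_{\{x,y\}:\,x\sim y}t_{xy}|u_n(y)-u_n(x)|.
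\]
We let $\eps\to0$ along a sequence.
\end{proof}

\subsection{Stationary flows}

Every vector of $\mathcal P$ is the mean of a flow that respects the capacities.

\begin{proposition}\label{prop-dual}
For every $\eta\in\mathcal P$ there is a stationary family $z(x,y)=-z(y,x)$, $x\sim y$, such that almost surely
\[
|z(x,y)|\leqslant t_{xy},\qquad\sum_{y\sim x}z(x,y)=0,
\]
and such that $w(x)=\frac12\sum_{y\sim x}z(x,y)(a(y)-a(x))$ has mean $\langle w\rangle=\eta$.
\end{proposition}

\begin{proof}
The stationary, antisymmetric, square integrable families $F(x,y)$ form a Hilbert space $\mathcal H$ for the scalar product
\[
(F,F')=\Big\langle\frac12\sum_{y\sim x}F(x,y)F'(x,y)\Big\rangle .
\]
The seminorm $\mathcal N(F)=\langle\frac12\sum_{y\sim x}t_{xy}|F(x,y)|\rangle$ is continuous on $\mathcal H$. Consider the subspace formed by the families
\[
F_{\xi,f}(x,y)=\xi\cdot(a(y)-a(x))+f(y)-f(x),\qquad\xi\in W_1,\ f\in\mathcal L .
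\]
We have $|\eta\cdot\xi|\leqslant\nu(\xi)\leqslant\mathcal N(F_{\xi,f})$. So $F_{\xi,f}\mapsto\eta\cdot\xi$ is a well defined linear form dominated by $\mathcal N$. By the Hahn--Banach and Riesz theorems, there is $z\in\mathcal H$ with
\[
(z,F_{\xi,f})=\eta\cdot\xi,\qquad(z,F)\leqslant\mathcal N(F)\quad\text{for all }F\in\mathcal H .
\]
The choice $F=z\one_{\{|z|>t\}}$ gives $|z|\leqslant t$, and the choice $f=0$ gives $\langle w\rangle=\eta$.

It remains to show that $b(x)=\sum_{y\sim x}z(x,y)$ vanishes. For any bounded stationary family $F(x,y)$, the sum of $\EE F(x,y)$ over neighbors $x\in\pi^{-1}(\gamma)$, $y\in\pi^{-1}(\gamma')$ depends only on $\gamma^{-1}\gamma'$. This yields the mass transport identity
\[
\Big\langle\sum_{y\sim x}F(x,y)\Big\rangle=\Big\langle\sum_{y\sim x}F(y,x)\Big\rangle .
\]
Applied to $z(x,y)f(y)$, it gives $\langle fb\rangle=-(z,F_{0,f})=0$ for all $f\in\mathcal L$. Take for $f(x)$ the conditional expectation of $b(x)$ given the capacities inside $B(x,R)$, and let $R\to\infty$. We get $\langle b^2\rangle=0$.
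\end{proof}

\subsection{Lower bound}

We call a field \emph{simple} if it is a finite sum $\sum_i\chi_i\eta_i$, where $\eta_i\in\mathcal P$, $\chi_i\in C_c^\infty(\g)$, $\chi_i\geqslant0$ and $\sum_i\chi_i\leqslant1$. Every field in $C_c^\infty(\g;\mathcal P)$ is a $C^1$ limit of simple fields supported in a fixed compact set. To see this, convolve it with a Euclidean mollifier, replace the integral by a Riemann sum, and multiply by a constant slightly smaller than $1$. By separability, there is a countable family $\mathcal D$ of simple fields such that
\begin{equation}\label{eq-countable}
\F(E)=\sup_{\eta\in\mathcal D}\int_E\dv\eta\qquad\text{whenever }|E|<\infty .
\end{equation}
We write $\partial_{v,r}A$ for the set of edges of $\partial A$ that lie inside $B(v,r)$.

\begin{proposition}\label{prop-lower}
For every simple field $\eta$ there is $R<\infty$ with the following property. Given $M<\infty$, let
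\[
X_n^v=\min\Big\{t(\partial_{v,Rn}A)-\frac1n\sum_{x\in A}\dv\eta(x^{n,v}):A\text{ finite},\ |\partial A|\leqslant Mn^{d-1}\Big\}.
\]
Then for every $\eps>0$ there is $c>0$ such that, for $n$ large and all $v\in V$,
\[
\PP(X_n^v\leqslant-\eps n^{d-1})\leqslant4e^{-cn^{d-1}} .
\]
\end{proposition}

\begin{proof}
It is enough to treat $v=o$, and then to increase $R$ by one. Write $\eta=\sum_i\chi_i\eta_i$, and let $z_i,w_i$ be given by Proposition \ref{prop-dual} for $\eta_i$. The antisymmetric function
\[
Z(x,y)=\sum_i\frac{\chi_i(x^n)+\chi_i(y^n)}2\,z_i(x,y)
\]
satisfies $|Z|\leqslant t$. We choose $R$ so that $B(o,Rn)$ contains every vertex with position in $\bigcup_i\supp\chi_i$, together with its neighbors. Since the $z_i$ have no divergence, every finite $A$ satisfies
\begin{align*}
t(\partial_{o,Rn}A)\geqslant\sum_{x\in A}\sum_{y\sim x}Z(x,y)
&=\sum_{x\in A}\sum_i\sum_{y\sim x}\frac{\chi_i(y^n)-\chi_i(x^n)}2\,z_i(x,y)\\
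&=\frac1n\sum_{x\in A}\big(\dv\eta(x^n)+h_n(x)\big)+O(n^{d-2}).
\end{align*}
Here we used Lemma \ref{lem-pos} (iii), the error term is uniform in $A$ and $t$, and
\[
h_n(x)=\sum_i\nabla\chi_i(x^n)\cdot(w_i(x)-\eta_i).
\]
The function $h_n$ is uniformly bounded and supported in $B(o,Rn)$. Fix $\beta\in(0,1)$ and let $r=\beta n$. If $|\partial A|\leqslant Mn^{d-1}$, then \eqref{eq-smooth} and the symmetry of $k_r$ give
\begin{equation}\label{eq-hn}
\Big|\sum_{x\in A}h_n(x)\Big|\leqslant CM\beta n^d+\sum_y|k_rh_n(y)|.
\end{equation}

The last sum does not depend on $A$, and we claim that its expectation is $o(n^d)$. Define $h_n'$ like $h_n$, with $w_i(x)$ replaced by its conditional expectation given the capacities inside $B(x,L)$. By martingale convergence and stationarity,
\[
\EE\sum_y|k_r(h_n-h_n')(y)|\leqslant\EE\sum_x|h_n(x)-h'_n(x)|\leqslant\eps_Ln^d,
\]
where $\eps_L\to0$ as $L\to\infty$. For fixed $L$, the variance of $k_rh_n'(y)$ is $O(r^{-d})$. Its mean is $O(1/r)$ by \eqref{eq-kernel}, because $\EE h_n'$ sums to zero on each fiber of $\pi$. Only $O(n^d)$ vertices $y$ contribute, so the claim follows.

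As $\beta$ is arbitrary in \eqref{eq-hn}, the negative part of $X_n^o/n^{d-1}$ tends to zero in $L^1$. Hence, for $n$ large, any median of $X_n^o$ is at least $-\eps n^{d-1}/2$.

Now $X_n^o$ is a minimum of finitely many affine functions of the capacities. Each has at most $Mn^{d-1}$ nonzero coefficients, all equal to $1$. So $X_n^o$ is concave, and Lipschitz for the Euclidean norm with constant $\ell=(Mn^{d-1})^{1/2}$. Talagrand's inequality \cite[Corollary 4.10]{Ledoux} states that such a function of independent variables in $[0,1]$ deviates from a median by $b$ or more with probability at most $4\exp(-b^2/4\ell^2)$. We take $b=\eps n^{d-1}/2$.
\end{proof}

The exponential bound is needed because an admissible set may carry most of its volume at a distance much larger than $n$ from the origin. It lets us treat all relevant locations at once.

\begin{corollary}\label{cor-liminf}
Almost surely, the following holds. Let $A_n$ be finite sets with $|\partial A_n|=O(n^{d-1})$, and let $v_n^j\in B(o,n^{2d})$ be base points satisfying \eqref{eq-drops}. Then
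\[
\liminf_n\frac{t(\partial A_n)}{n^{d-1}}\geqslant\sum_j\F(E_j).
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop-lower} and the Borel--Cantelli lemma, almost surely
\[
\liminf_n\ \min_{v\in B(o,n^{2d})}X_n^v/n^{d-1}\geqslant0
\]
for all $\eta\in\mathcal D$ and all integers $M$. Choose $\eta^j\in\mathcal D$ for finitely many $j$. The corresponding balls around the $v_n^j$ are disjoint for $n$ large, so the lower limit in the statement is at least $\sum_j\int_{E_j}\dv\eta^j$. The sets $E_j$ have finite measure by \eqref{eq-iso}, and we conclude with \eqref{eq-countable}.
\end{proof}

\section{Coarse graining}\label{sec-cg}

\subsection{Good vertices}

At a $k$-good vertex $x$, any two open paths from $B(x,k/5)$ to the complement of $B(x,k/2)$ are joined by an open path inside $B(x,k/2)$. We call \emph{crossing} at $x$ an open path inside $B(x,k)$ from $B(x,k/10)$ to distance $k$. All crossings at $x$ belong to the same open cluster, which we denote by $\K(x)$. Two facts follow directly.
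\begin{enumerate}[(a)]
\item An open cluster that contains a $k$-good vertex $x$ and leaves $B(x,k/2)$ is equal to $\K(x)$.
\item If $x\sim y$ are both $k$-good, their crossings are joined inside $B(x,k/2)$. In particular $\K(x)=\K(y)$.
\end{enumerate}

\begin{lemma}\label{lem-density}
Almost surely, the following statements hold.
\begin{enumerate}[i.]
\item For all $v_n\in B(o,n^{2d})$, $\lambda_n^{v_n}(\Cinf)$ converges vaguely to the constant density $\theta$.
\item Let $U$ be open and connected, and let $Q\subset U$ be compact. For $n$ large, any two vertices of $\Cinf$ with positions in $Q$ are joined by an open path with positions in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=10\lceil(\log n)^3\rceil$. By Theorem \ref{thm-CMT} and the Borel--Cantelli lemma, for $n$ large every vertex of $B(o,2n^{2d})$ is $k$-good, and belongs to $\Cinf$ as soon as its cluster reaches distance $k$ from it.

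For (i), apply \eqref{eq-lln} to the indicator that the cluster of $x$ reaches distance $k$, whose mean tends to $\theta$. Take a union bound over the base points, and let $\chi$ range over a countable family that determines vague convergence.

For (ii), we may assume that $U$ is bounded. Follow the path given by Lemma \ref{lem-pos} (iv). By (b), the crossings at its vertices are all joined within its $k$-neighborhood. The two endpoints belong to $\Cinf$, so each is joined to its own crossing within that neighborhood.
\end{proof}

\subsection{Cutsets with few edges}

When $p<1$, the edge boundary of a large piece of $\Cinf$ is typically of volume order, because of the closed edges in its bulk. We now fill the holes without increasing the capacity.

Two geometric facts are needed, for which we refer to the proof of \cite[Lemma 2.1]{CMT}. First, the complement of a finite set has exactly one infinite component. Second, there is $R_0$ such that every cycle of $G$ is a sum modulo $2$ of cycles of length at most $R_0$. The second fact has the following consequence \cite{BB,Timar}.

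\begin{lemma}\label{lem-Timar}
If $S$ and $V\setminus S$ are connected, then any two vertices of $S$ adjacent to $V\setminus S$ are joined by a chain of such vertices, with steps of length at most $R_0$.
\end{lemma}

\begin{proof}
Split $\partial S$ into two nonempty sets $\Pi_1$ and $\Pi_2$. There is a cycle that uses exactly one edge from each. Hence some cycle of length at most $R_0$ has an odd number of edges in $\Pi_1$. It has an even number of edges in $\partial S$, so it meets $\Pi_2$ as well. Since the splitting was arbitrary, the claim follows.
\end{proof}

\begin{proposition}\label{prop-clean}
There are a constant $C_0$ and an almost surely finite random variable $L_0$ with the following property. Let $D\ni o$ be finite and connected in $G$, let $S\supset D$ be finite, and set
\[
\ell=C_0\big(t(\partial S)+|\partial D|\big)+L_0 .
\]
Then there is a set $A$, containing $D$ and every vertex joined to $D$ by an open path inside $S$, such that
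\[
t(\partial A)\leqslant t(\partial S),\qquad|\partial A|\leqslant\ell,\qquad A\subset B(o,\ell^2).
\]
\end{proposition}

\begin{proof}
\emph{A Peierls estimate.} Let $k>R_0$ be a multiple of $10$ and let $\eps_0>0$. A vertex $x$ is \emph{defective} if it is not $k$-good, or if $B(x,k)$ contains an edge with $0<t_e\leqslant\eps_0$.

Fix a maximal set of vertices with mutual distances larger than $k$, and call its elements \emph{sites}. By \eqref{eq-growth}, a ball of radius $10k$ contains at most $b$ sites, where $b$ does not depend on $k$. A site $y$ is \emph{marked} if $B(y,3k)$ contains a defective vertex. This depends only on the capacities inside $B(y,4k)$. By Theorem \ref{thm-CMT}, we can fix $k$ and then $\eps_0$ so that the probability $q$ of being marked satisfies $2eb\,q^{1/(2b)}\leqslant1/2$.

A set of sites is \emph{linked} if it is connected by steps of length at most $3k$. A given site belongs to at most $(eb)^s$ linked sets of size $s$. Any $s/2$ sites include at least $s/(2b)$ sites with independent marks. Thus a given set of $s$ sites has at least $s/2$ marks with probability at most $2^sq^{s/(2b)}$. By the Borel--Cantelli lemma, there is an almost surely finite $s_0$ such that
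\begin{equation}\label{eq-Peierls}
\begin{gathered}
\text{every linked set of size $s\geqslant s_0$ that meets $B(o,s^3)$}\\
\text{has fewer than $s/2$ marked sites.}
\end{gathered}
\end{equation}

\emph{The modified configuration.} Open all edges inside $D$, close all edges of $\partial S$, and call the resulting configuration $\omega'$. In the rest of the proof, clusters, good vertices and $\K(\cdot)$ refer to $\omega'$, while defects and marks refer to the original capacities. A vertex that is not $k$-good is \emph{bad}.

The cluster $\mathsf C$ of $o$ is finite, and it is exactly the set that $A$ must contain. A closed edge of $\omega'$ has zero capacity or belongs to $\partial S$. So any finite union of clusters $A$ satisfies $t(\partial A)\leqslant t(\partial S)$. If $\mathsf C$ has diameter at most $k$, we take $A=\mathsf C$. From now on we assume that its diameter exceeds $k$. Then, by (a), $\K(x)=\mathsf C$ for every good $x\in\mathsf C$.

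Let $\Pi=\partial D\cup\{e\in\partial S:t_e>\eps_0\}$, so that $|\Pi|\leqslant|\partial D|+t(\partial S)/\eps_0$. If $x$ is bad, then $x$ is defective or $B(x,k)$ contains an edge of $\Pi$. Indeed, otherwise either this ball lies in $D$ and is entirely open, or it avoids $D$ and has not been modified.

\emph{A shell around $\mathsf C$.} Let $T$ be the set of vertices within distance $2k$ of a bad vertex. Let $O$ be the infinite component of $\{x:\dist(x,\mathsf C)>k\}$, and let $Y$ be the set of vertices of $O$ adjacent to $V\setminus O$. The set $V\setminus O$ is finite and connected.

Each $y\in Y$ is joined to $\mathsf C$ by a geodesic of length $k+1$. This geodesic contains a bad vertex. Otherwise (b) would give $\K(y)=\mathsf C$, whereas $\K(y)$ meets $B(y,k/10)$. Consequently $T$ contains both the geodesic and $B(y,R_0)$. By Lemma \ref{lem-Timar}, $Y$ lies in a single component $Z$ of $T$, and $Z$ meets $\mathsf C$.

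We now bound the size of $Z$. Let $Z'$ be finite and connected, with $Y\subset Z'\subset Z$. The infinite component of $V\setminus Z'$ avoids $Y$, so it is contained in $O$. Its complement $\widehat{Z'}$ is finite and connected, contains $o$ and $Z'$, and has at most $\Delta|Z'|$ boundary edges. By \eqref{eq-iso} and $\alpha\geqslant 1/2$,
\begin{equation}\label{eq-fill}
\widehat{Z'}\subset B(o,C|Z'|^2).
\end{equation}
The sites within distance $k$ of $Z'$ form a linked set, whose size $s$ satisfies $|Z'|\leqslant s|B(o,k)|$. By \eqref{eq-fill}, this set meets $B(o,s^3)$ once $s$ exceeds a constant. Each of its sites is within distance $3k$ of a bad vertex, so it is marked or within distance $4k$ of an edge of $\Pi$. At most $b|\Pi|$ sites are of the second kind. Therefore \eqref{eq-Peierls} gives $s\leqslant\max(s_0,C,2b|\Pi|)$. Since $Z'$ was arbitrary, $Z$ is finite and
\begin{equation}\label{eq-Z}
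|Z|\leqslant C(|\Pi|+s_0+1).
\end{equation}

\emph{Construction of $A$.} Let $P$ be a component of $V\setminus Z$. Its complement is connected, because $Z$ is. A vertex $x\in P$ adjacent to $Z$ does not belong to $T$, so all vertices of $B(x,2k)$ are good. By Lemma \ref{lem-Timar} and (b), $\K(x)$ is the same cluster $\K(P)$ for all such $x$.

Let $A_0$ be the union of the components with $\K(P)=\mathsf C$, and let $A_1$ be the union of the other components. The infinite component is part of $A_1$, since it lies at distance more than $k$ from $\mathsf C$.

The cluster $\mathsf C$ avoids $A_1$. Indeed, $\mathsf C$ meets $Z$. If it also meets $P$, it contains a vertex of $P$ adjacent to $Z$, and then $\K(P)=\mathsf C$.

No open path of $\omega'$ joins $A_0$ to $A_1$. Such a path would contain vertices $x\in A_0$ and $y\in A_1$, both adjacent to $Z$. If $\dist(x,y)\leqslant2k$, then (b) gives $\K(x)=\K(y)$. If $\dist(x,y)>2k$, then by (a) the cluster of the path equals both $\K(x)$ and $\K(y)$. Both cases contradict $\K(x)=\mathsf C\neq\K(y)$.

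Let $A$ be the union of the clusters that meet $A_0\cup\mathsf C$. We have shown that
\[
A_0\cup\mathsf C\subset A\subset A_0\cup Z\subset\widehat Z .
\]
Every edge of $\partial A$ has an endpoint in $Z$, so $|\partial A|\leqslant\Delta|Z|$. The proposition follows from \eqref{eq-fill} and \eqref{eq-Z}.
\end{proof}

\section{Isoperimetry and maximal flows}\label{sec-proofs}

We write $\kappa=\iota\theta^{-\alpha}$. In the first three subsections we work on the event $\{o\in\Cinf\}$ and let $n=\lceil N^{1/d}\rceil$, so that $n^d/N\to1$.

\subsection{Upper bound for the profile}

\begin{lemma}\label{lem-upper}
Almost surely on $\{o\in\Cinf\}$, $\limsup_Nn\Phi(N)\leqslant\kappa$.
\end{lemma}

\begin{proof}
Take $u$ and $U$ from Lemma \ref{lem-approx} (ii), and $A_n$ from Proposition \ref{prop-upper}. Let $H_n$ be the set of vertices joined to $o$ by an open path inside $A_n$. It is admissible. An open edge that leaves $H_n$ also leaves $A_n$, so $t(\partial H_n)\leqslant t(\partial A_n)$.

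We have $H_n\subset\Cinf$, and the positions of $H_n$ lie in $\supp u$. Since $\theta|\supp u|<1$, Lemma \ref{lem-density} (i) gives $|H_n|\leqslant N$ for $N$ large. For any compact $Q\subset U$, Lemma \ref{lem-density} (ii) shows that $H_n$ eventually contains all vertices of $\Cinf$ with position in $Q$. Thus $\liminf|H_n|/n^d\geqslant\theta|U|\geqslant1-\eps$, and
\[
\limsup_Nn\Phi(N)\leqslant\frac{\kappa+\eps}{1-\eps}.
\]
We let $\eps\to0$ along a sequence.
\end{proof}

\subsection{Positivity}

Apply Proposition \ref{prop-clean} with $D=\{o\}$ and $S=H$, and then \eqref{eq-iso}. We find that almost surely
\begin{equation}\label{eq-anchored}
t(\partial H)\geqslant c|H|^\alpha\qquad\text{for all large enough admissible }H .
\end{equation}
On $\{o\in\Cinf\}$ every admissible set has $t(\partial H)>0$, and there are finitely many of each size. Since $\Phi(N)\to0$ by Lemma \ref{lem-upper}, the smallest size of a set in $\mathcal O_N$ tends to infinity. Therefore, for $N$ large and all $H\in\mathcal O_N$,
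\begin{equation}\label{eq-size}
\Phi(N)\geqslant c|H|^{-1/d}\geqslant c/n .
\end{equation}

\begin{proof}
(Proposition \ref{prop-pos}). We have already seen that $\iota<\infty$. Lemma \ref{lem-upper} and \eqref{eq-size} give $\iota>0$.

Suppose that $\nu(\xi)=0$ for some $\xi\neq0$. Take cutoff functions $u$ on $\g$ and $\psi$ on $\mathbb R$, both equal to $1$ near $0$, and let $u_\eps(g)=u(g)\psi(\xi\cdot a(g)/\eps)$. The horizontal gradient of the second factor is a multiple of $\xi$. Hence $\int\nu(\nabla u_\eps)\leqslant C\eps$, while $|\{u_\eps=1\}|\geqslant c\eps$. By \eqref{eq-sob}, $\iota\leqslant C\eps^{1-\alpha}$ for all small $\eps$, a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-profile} and \ref{thm-shape}}

\begin{proof}
Fix a realization with $o\in\Cinf$ for which all the almost sure statements above hold. Consider any sequence of values of $N$ tending to infinity, and any $H_N\in\mathcal O_N$. It is enough to find a subsequence and base points $v_n$ along which $n\Phi(N)\to\kappa$, $|H_N|/N\to1$, and $\mu_{H_N}^{v_n}$ converges weakly to an element of $\mathcal W$. We may assume that the values of $n$ are distinct.

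By Lemma \ref{lem-upper} and \eqref{eq-size},
\[
cn^d\leqslant|H_N|\leqslant n^d,\qquad t(\partial H_N)\leqslant Cn^{d-1}.
\]
We may thus assume that $|H_N|/n^d\to h\in(0,1]$. Proposition \ref{prop-clean}, with $D=\{o\}$ and $S=H_N$, provides sets $A_n\supset H_N$ such that, for $N$ large,
\[
t(\partial A_n)\leqslant t(\partial H_N),\qquad|\partial A_n|\leqslant Cn^{d-1},\qquad A_n\subset B(o,n^{2d}).
\]
Let $v_n^j$ and $E_j$ be given by Proposition \ref{prop-compact} (ii). After a further extraction, $\lambda_n^{v_n^j}(H_N)$ converges vaguely to a measure $\mu_j$ for each $j$. We have $H_N\subset A_n\cap\Cinf$, so by Lemma \ref{lem-density} (i) the density of $\mu_j$ is at most $\min(\one_{E_j},\theta)=\theta\one_{E_j}$. Together with \eqref{eq-tight}, this gives
\begin{equation}\label{eq-mass}
h\leqslant\sum_j\mu_j(\g)\leqslant\theta\sum_j|E_j|.
\end{equation}
Now Lemma \ref{lem-upper}, Corollary \ref{cor-liminf} and \eqref{eq-mass} yield
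\begin{align*}
\kappa h&\geqslant\limsup\frac{t(\partial H_N)}{n^{d-1}}\geqslant\liminf\frac{t(\partial H_N)}{n^{d-1}}\geqslant\sum_j\F(E_j)\\
&\geqslant\iota\sum_j|E_j|^\alpha\geqslant\iota\Big(\sum_j|E_j|\Big)^\alpha\geqslant\kappa h^\alpha\geqslant\kappa h .
\end{align*}
All these inequalities are therefore equalities. Since $\kappa>0$ and $\alpha<1$, we get $h=1$ and $n\Phi(N)\to\kappa$. By the strict subadditivity of $b\mapsto b^\alpha$, exactly one set $E_j$ has positive measure. That set has volume $1/\theta$ and is isoperimetric.

Finally, equality in \eqref{eq-mass} forces $\mu_j=\theta\one_{E_j}$, which belongs to $\mathcal W$. The probability measures $\mu_{H_N}^{v_n^j}$ converge vaguely to this probability measure, so they converge weakly.
\end{proof}

\subsection{Proof of Theorem \ref{thm-flow}}

\begin{proof}
Let $D_n=\{x:x^n\in U\}$, and let $I$ be the infimum in the statement. It is finite by \eqref{eq-div}, and $I\geqslant\iota|U|^\alpha>0$.

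Let $E\supset U$ have finite measure and let $r>1$. Then $\delta_rE$ contains the neighborhood $\delta_rU$ of $\overline U$. Lemma \ref{lem-approx} (i) and Proposition \ref{prop-upper} show that, almost surely,
\[
\limsup_n n^{1-d}\Flow(D_n)\leqslant r^{d-1}\F(E).
\]
Using countably many $E$ and $r$, we find that the upper limit is at most $I$.

For the lower bound, fix $0<r<r'<1$ and a function $u\in C_c^\infty(U;[0,1])$ equal to $1$ on $\delta_{r'}U$. By Lemma \ref{lem-pos} (iii), the sum of $|u(x^n)-u(y^n)|$ over the edges is $O(n^{d-1})$. So for some $b_n\in(0,1)$, the set $\{x:u(x^n)>b_n\}$ has $O(n^{d-1})$ boundary edges. Let $D_n'\subset D_n$ be the component of $o$ in this set. Its boundary is contained in that of the whole set, so $|\partial D_n'|=O(n^{d-1})$. The open set $\delta_{r'}U$ is connected, since dilations join each of its points to $0$. By Lemma \ref{lem-pos} (iv), $D_n'$ eventually contains every vertex with position in $\delta_r\overline U$.

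Choose a finite set $S_n\supset D_n$ with $t(\partial S_n)\leqslant\Flow(D_n)+1=O(n^{d-1})$. Proposition \ref{prop-clean} gives a finite set $A_n\supset D_n'$ with $t(\partial A_n)\leqslant t(\partial S_n)$ and $|\partial A_n|=O(n^{d-1})$. Take a subsequence that realizes the lower limit of $n^{1-d}\Flow(D_n)$. By Proposition \ref{prop-compact} (i), we may assume that $\lambda_n^o(A_n)\to\one_E$, where $E$ has finite measure and contains $\delta_rU$ up to a null set. Corollary \ref{cor-liminf} gives
\[
\liminf_n n^{1-d}\Flow(D_n)\geqslant\F(E)\geqslant r^{d-1}I .
\]
We conclude by letting $r\to1$.
\end{proof}

\end{document}
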